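\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{qu}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Orb}{\mathcal{O}}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\tw}{tw}

\title[Infinite contact mapping class groups]{Contact mapping class groups of hyperbolic $3$-manifolds can be infinite}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the contact structure of an Anosov Reeb flow with orientable foliations on a closed hyperbolic $3$-manifold has a contactomorphism that is smoothly isotopic to the identity but has infinite order up to contact isotopy. This gives exotic contactomorphisms of infinite order on hyperbolic rational homology spheres, as well as infinite families of Legendrian and transverse knots with the same classical invariants.
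\end{abstract}

\maketitle

\section{Introduction}
Infinite families of objects on a $3$-manifold are usually caused by essential spheres and tori, and one expects finiteness when there are none. On the smooth side, a closed hyperbolic $3$-manifold has finite mapping class group, by Mostow rigidity and the work of Gabai, Meyerhoff and Thurston \cite{GMT}. On the contact side, Colin, Giroux and Honda \cite{CGH} proved that such a manifold carries finitely many tight contact structures up to isotopy. They also proved that a knot type in the tight $3$-sphere has finitely many Legendrian representatives with a given Thurston-Bennequin invariant. This leads to two questions about a tight contact structure $\xi$ on a closed hyperbolic manifold $M$. Is the contact mapping class group $\pi_0\Cont(M,\xi)$ finite? Does a framed knot type in $(M,\xi)$ have only finitely many Legendrian representatives?

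The first question is about the kernel $K(M,\xi)$ of the map
$$\pi_0\Cont(M,\xi)\longrightarrow\pi_0\Diff(M).$$
On $S^1\times S^2$ this kernel contains an element of infinite order, which was found by Gompf (see \cite{DG}). Giroux and Massot \cite{GM} computed it for Legendrian circle bundles over closed orientable surfaces of higher genus, where it is finite cyclic. A non-trivial element of $K(M,\xi)$ is called \emph{exotic} if the homotopy theory of plane fields does not detect it. The first exotic elements of infinite order were found by Fern\'andez and Mu\~noz-Ech\'aniz \cite{FM}, and they are Dehn twists along the sphere of a connected sum. To our knowledge no element of infinite order was known on a hyperbolic manifold, and no exotic one on an irreducible manifold. We answer both questions in the negative.

\begin{thm}\label{main}
Let $\alpha$ be a contact form on a closed hyperbolic $3$-manifold $M$ whose Reeb flow is Anosov with orientable foliations, and let $\xi=\ker\alpha$. Then there is a contactomorphism $f$ of $(M,\xi)$, smoothly isotopic to the identity, with the following properties.
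\begin{enumerate}
\item For every closed Reeb orbit $\gamma$, no two of the knots $f^n(\gamma)$, $n\in\Z$, are transversely isotopic.
\item The class of $f$ has infinite order in $\pi_0\Cont(M,\xi)$.
\item The knot type of every closed Reeb orbit has infinitely many Legendrian representatives that are isotopic as framed knots but pairwise not Legendrian isotopic.
\end{enumerate}
\end{thm}

The contact structures in question are universally tight, and they exist on rational homology spheres. There one can say more.

\begin{thm}\label{exotic}
If the manifold in Theorem \ref{main} is a rational homology sphere, then a power of $f$ is exotic of infinite order. In particular, for $|n|\geq5$ the $n$-surgery on the figure-eight knot carries, for one of its orientations, a universally tight contact structure with an exotic contactomorphism of infinite order.
\end{thm}

The proof has two halves. By work of Barbot and Fenley there is a homeomorphism $h$ of $M$, homotopic to the identity, that permutes the Reeb orbits and shifts each free homotopy class of closed orbits along itself. We first use an open book to replace $h$ by a contactomorphism that acts in the same way on transverse isotopy classes of orbits (Proposition \ref{realise}). We then show that distinct closed orbits are never transversely isotopic (Proposition \ref{distinct}), although freely homotopic ones are smoothly isotopic by a theorem of Barthelm\'e and Fenley \cite{BF}.

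The use of complete connections in the second half follows Bowden's proof that contact perturbations of Reebless foliations are universally tight \cite{Bo}. There a contact structure transverse to the fibres of a thickened torus is completed to a connection and straightened to a standard model (compare \cite{ETh}), and one then reads off slopes on the tori. Here we consider two freely homotopic orbits. In a suitable cyclic cover of their complement the contact structure is a complete connection over an annulus. Its maximal Legendrian twisting can then be computed exactly, and it records how far apart the two orbits are in their free homotopy class.

Several other ingredients have precedents. Bowden and Colin \cite{BC} use slopes in cyclic covers of $M$ itself to detect which classes contain closed orbits. Legendrian knots distinguished by their position in a layer of twisting appear in Ghiggini's work on $T^3$ \cite{Gh}. That orbit equivalent Anosov flows have isomorphic contact structures is known in several forms \cite{BM,Ma,BoM}. What we need in addition is control of the isomorphism on closed orbits, and we obtain it from Giroux's uniqueness argument for open books \cite{Gi}. No holomorphic curves are used. In Section \ref{notions} we compare different notions of triviality for contactomorphisms and prove Theorem \ref{exotic}.

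\subsection*{Conventions:} Manifolds are oriented, and contact structures are smooth, positive and cooriented. Contactomorphisms preserve the coorientation. Transverse knots, including Reeb orbits, are oriented by the contact form, and closed orbits are traversed once. Throughout, $\alpha$ is a contact form on a closed connected $3$-manifold $M$ whose Reeb field $R$ generates an Anosov flow $\Phi_t$ with orientable weak foliations. We write $G=\pi_1(M)$.

\section{Anosov Reeb flows and open books}
The lift of the flow to the universal cover $\widetilde M$ is a principal $\R$-bundle over a plane $\Orb$, the \emph{orbit space}. The weak stable and unstable foliations descend to a pair of transverse $C^1$-foliations of $\Orb$. Barbot \cite{Ba2} showed that an Anosov Reeb flow is \emph{skew}, and the structure of skew flows is as follows.

\begin{thm}[Barbot \cite{Ba1}, Fenley \cite{Fe}]\label{skew}
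There is a homeomorphism
$$\Orb\cong\{(x,y)\in\R^2 \mid x<y<x+1\}$$
taking the two foliations to the coordinate foliations, for which the following hold.
\begin{enumerate}
\item The group $G$ acts diagonally, by increasing homeomorphisms of $\R$ that commute with $x\mapsto x+1$. A non-trivial element with a fixed point in $\R$ has exactly two in $[0,1)$, one attracting and one repelling.
\item The shift $(x,y)\mapsto(x+1,y+1)$ is induced by a homeomorphism of $\widetilde M$ that commutes with $G$ and takes oriented orbits to oriented orbits.
\end{enumerate}
\end{thm}

The map in (2) descends to a homeomorphism $h$ of $M$, which is homotopic to the identity because $M$ is aspherical.

Fix a closed orbit $\gamma$ and a lift $o_0\in\Orb$. Let $u$ be the generator of the stabiliser of $o_0$ that translates the corresponding orbit of $\widetilde M$ forwards. The fixed points of $u$ in $\R$ form an increasing sequence $(x_l)_{l\in\Z}$ with $x_{l+2}=x_l+1$, and its fixed points in $\Orb$ are
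$$o_l=(x_l,x_{l+1}),\qquad l\in\Z.$$
Each $o_l$ has stabiliser $\langle u\rangle$, since $(x,y)\mapsto(y,x+1)$ commutes with $G$. The direction in which $u$ translates the orbit over $o_l$ is determined by which of the two leaves through $o_l$ it expands. Hence $u$ translates this orbit forwards for even $l$ and backwards for odd $l$.

It follows that the closed orbits in the cover $M_u=\widetilde M/\langle u\rangle$ form a sequence $\gamma_l$, indexed like the $o_l$. They leave every compact set as $|l|\to\infty$. Those that represent $u$ are the $\gamma_{2n}$, and $\gamma_{2n}$ projects to $h^n(\gamma)$.

\subsection{Adapted open books}
Let $B$ be a link of closed orbits. Near each component we use positively oriented tubular coordinates $(\varphi,r,\theta)$, with $\varphi,\theta\in\R/\Z$. We require that $\varphi$ increases along the orbit and that the coordinates induce the framing given by the weak stable leaf. A smooth map $\pi\colon M\setminus B\to\R/\Z$ is \emph{standard} if near each component of $B$ it has the form
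$$\pi=p\,\theta+q\,\varphi,\qquad p,q\in\Z,\quad p\geq1,$$
in some such coordinates. Two homotopic standard maps differ by a bounded real function.

\begin{defn}
A contact form with Reeb field $R'$ is \textbf{adapted} to a pair $(B,\pi)$, with $\pi$ standard, if $B$ consists of oriented orbits of $R'$ and $d\pi(R')>0$ on $M\setminus B$.
\end{defn}

In this case $\pi$ is a fibration and $(B,\pi)$ is a rational open book. We call a standard map \emph{progressing} if there are constants $\delta,C>0$ such that it increases by at least $\delta T-C$ along every orbit segment of $R$ of length $T$. This depends only on the homotopy class of the map. The next lemma is a version of the usual averaging construction of cross sections (compare \cite{Fr}).

\begin{lem}\label{adapt}
A progressing standard map is homotopic to a standard map $\pi$ such that $\alpha$ is adapted to $(B,\pi)$.
\end{lem}
\begin{proof}
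Consider a component of $B$, of period $T_0$. Along an orbit in its local stable manifold $\theta$ stays bounded and $\varphi$ tends to infinity, so $q>0$. Since the foliations are orientable, we can choose tubular coordinates in which $\dot\varphi=1/T_0$ on the orbit and the linearised flow in the normal direction is generated by a constant matrix with eigenvalues $\pm\kappa$. After a shear this matrix is
$$\begin{pmatrix}-\kappa&0\\ L&\kappa\end{pmatrix}$$
with $L$ as large as we like. Its angular velocity at a unit vector $(v_1,v_2)$ is $Lv_1^2+2\kappa v_1v_2\geq-\kappa^2/L$. So for large $L$ the function $p\theta+q\varphi$ has derivative along $R$ bounded below by a positive constant near $B$. Let $\pi_0$ be a standard map in the given class that has this form, and let $U$ be a neighbourhood of $B$ on which the bound holds.

The function $d\pi_0(R)$ is bounded, and hence so is
$$w=\frac1T\int_0^T\!\!\int_0^t d\pi_0(R)\circ\Phi_s\,ds\,dt$$
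for each $T>0$. The map $\pi_1=\pi_0+w$ satisfies
$$d\pi_1(R)=\frac1T\int_0^Td\pi_0(R)\circ\Phi_s\,ds\geq\frac\delta2$$
once $T$ is large. Since the derivative of $\log r$ along $R$ is bounded, there is a cut off function $\chi$, equal to $0$ near $B$ and to $1$ outside $U$, with $|d\chi(R)|$ arbitrarily small. Then $\pi=\pi_0+\chi w$ is standard, and
$$d\pi(R)=(1-\chi)\,d\pi_0(R)+\chi\,d\pi_1(R)+w\,d\chi(R)>0.\qedhere$$
\end{proof}

Recall that a \emph{Birkhoff section} is an immersed compact surface whose interior is embedded and transverse to the flow, whose boundary covers closed orbits, and which meets every orbit segment of some fixed length. We orient it by $d\alpha$, so that each boundary component has a sign.

\begin{thm}[Asaoka-Bonatti-Marty \cite{ABM}]\label{Birkhoff}
A skew Anosov flow on a closed oriented $3$-manifold has a Birkhoff section all of whose boundary components have the same sign.
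\end{thm}

For a Reeb flow this sign is positive, by Stokes' Theorem. So if $S$ is such a section, with boundary link $B$, then the class dual to $S$ is represented by a standard map $\pi_0$. Both $S$ and $\pi_0$ extend to the compact manifold obtained by blowing up $B$. Therefore the increase of $\pi_0$ along an orbit segment differs by a bounded amount from the number of intersections of the segment with $S$. Thus $\pi_0$ is progressing, and by Lemma \ref{adapt} the form $\alpha$ is adapted to some open book.

By a \emph{braid} we mean a knot in $M\setminus B$ on which $d\pi$ is positive. The following is Giroux's argument \cite{Gi}, in the rational setting of \cite{BEV}, with the closed orbits carried along.

\begin{lem}\label{Giroux}
Let $\alpha_0,\alpha_1$ be contact forms adapted to $(B,\pi)$. Then there is a contactomorphism $g\colon(M,\ker\alpha_0)\to(M,\ker\alpha_1)$, smoothly isotopic to the identity, with the following property. Let $\beta_0,\beta_1$ be closed Reeb orbits of $\alpha_0,\alpha_1$ that are either the same component of $B$ or are isotopic through braids. Then $g(\beta_0)$ is transversely isotopic to $\beta_1$.
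\end{lem}
\begin{proof}
Put $\alpha_s=(1-s)\alpha_0+s\alpha_1$. Choose $r_0$ so small that $\alpha_0$ and $\alpha_1$ are positive on $\partial_\varphi-\frac qp\partial_\theta$ for $r\leq r_0$. Let $\rho$ be a non-decreasing function of $r$ that equals $r^2$ near $B$ and is constant for $r\geq r_0$, with the same constant at all components. Then $\nu=\rho\,d\pi$ is a smooth $1$-form on $M$ with $\nu\wedge d\nu=0$.

The form $\alpha_s\wedge d\nu$ is non-negative, and it is positive near $B$. The form $\nu\wedge d\alpha_s$ is positive away from $B$, because it is linear in $s$ and both $\alpha_0$ and $\alpha_1$ are adapted. Their sum is therefore a volume form. Consequently there is an $L_0$ such that $\alpha_s+L\nu$ is a contact form for all $(s,L)$ in
$$\Omega=\big(\{0,1\}\times[0,\infty)\big)\cup\big([0,1]\times[L_0,\infty)\big).$$
Gray's Theorem, applied along a path in $\Omega$ from $(0,0)$ to $(1,0)$, gives $g$. Since $\Omega$ is simply connected, the contact isotopy class of $g$ does not depend on the path.

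Let $\beta_s$ be an isotopy through braids. For $L$ large, $\beta_s$ is positively transverse to $\ker(\alpha_s+L\nu)$ for every $s$. For $s=0,1$ this holds for every $L\geq0$. So along a suitable path in $\Omega$ we have a family of transverse knots that joins $\beta_0$ to $\beta_1$, and Gray's isotopy turns it into a transverse isotopy from $g(\beta_0)$ to $\beta_1$. A component of $B$ is transverse to all of these contact structures, so the same argument applies to it.
\end{proof}

\section{Closed orbits as transverse knots}
Choosing a section of $\widetilde M\to\Orb$, we can write
$$\widetilde M=\Orb\times\R,\qquad\alpha=dz+\lambda,$$
where $d\lambda$ is an area form on $\Orb$. In other words $\xi$ is a complete connection with positive curvature. We begin with connections of this kind over an open annulus $A$.

A \emph{core} of $A\times\R$ is a knot isotopic to an essential simple closed curve in $A\times\{0\}$. Any curve disjoint from a core $\Lambda$ and homologous to it in $A\times\R$ is homologous, in the complement of $\Lambda$, to a unique longitude. It thus defines a framing of $\Lambda$. The framing defined by a far away translate of $\Lambda$ in the $z$-direction will be called the \emph{vertical framing}.

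\begin{lem}\label{connection}
Let $\lambda$ be a $1$-form on $A$ with $d\lambda>0$, and consider the contact structure $\ker(dz+\lambda)$ on $A\times\R$. The contact framing of a Legendrian core is at most its vertical framing. Equality holds for some Legendrian core if $\lambda$ has integral zero over some essential simple closed curve.
\end{lem}
\begin{proof}
A Legendrian core, together with a smooth isotopy to a curve in $A\times\{0\}$, lies over a compact essential subannulus $A_0$. Choose an area preserving diffeomorphism from $A_0$ to an annulus $S^1\times[v_0,v_1]$ in $(T^*S^1,ds\wedge dv)$. After a translation in $v$ the forms $\lambda$ and $-v\,ds$ have the same period, so $\lambda=-v\,ds+dF$ for some function $F$. Replacing $z$ by $z+F$ embeds $A_0\times\R$ into $(J^1S^1,dz-v\,ds)$. This embedding preserves the contact form, the cores and their vertical framings.

After rescaling $(v,z)$, any compact subset of $J^1S^1$ lies in a standard neighbourhood of the Legendrian unknot with $tb=-1$ in the tight $3$-sphere. Cores become unknots, and the vertical framing becomes the framing $-1$. The first claim is now Bennequin's inequality $tb\leq-1$ \cite{Be}.

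A simple closed curve on which $\lambda$ has integral zero lifts to a closed Legendrian curve with embedded projection. The contact framing of this curve is given by $\partial_z$, and it is therefore the vertical framing.
\end{proof}

The same argument embeds every compact subset of $\widetilde M$ into the standard contact $\R^3$. This recovers the known fact that $\xi$ is universally tight.

\subsection{Twisting around a pair of orbits}
Let $i<j$ be even integers. The preimage in $\widetilde M$ of $M_u\setminus(\gamma_i\cup\gamma_j)$ is
$$Y=(\Orb\setminus\{o_i,o_j\})\times\R.$$
Its fundamental group is free on two positively oriented meridians $\mu_i,\mu_j$. By a theorem of Nielsen, an automorphism of a free group of rank two that acts trivially on homology is inner. Hence the conjugacy class of $\mu_i\mu_j$ does not depend on the choice of such a basis, and it is preserved by $u$. Let $\widehat Y$ be the cover of $Y$ that belongs to $\langle\mu_i\mu_j\rangle$. Then
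$$\widehat Y=A\times\R,$$
where $A$ is an annulus covering $\Orb\setminus\{o_i,o_j\}$. The deck transformation $u$ lifts to $\widehat Y$. The lift is unique because $\langle\mu_i\mu_j\rangle$ is its own normaliser, and we again denote it by $u$.

Since $u$ acts properly, the translates $u^m\Lambda$ of a core $\Lambda$ leave every compact set. For large $m$ the curve $u^m\Lambda$ defines a framing of $\Lambda$, which we call a \emph{deck framing}. It is carried along by any given isotopy of $\Lambda$ once $m$ is large enough. We will see in the next proof that it does not depend on $m$. Set
$$\tw(\gamma_i,\gamma_j)=\max_\Lambda\big(\text{contact framing of }\Lambda-\text{deck framing of }\Lambda\big),$$
where $\Lambda$ runs over the Legendrian cores of $\widehat Y$. The Reeb flow plays no role in this definition.

\begin{prop}\label{twisting}
We have $|\tw(\gamma_i,\gamma_j)|=j-i$.
\end{prop}
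\begin{proof}
We construct a particular core $c$. Let $\sigma\subset\Orb$ be a smooth curve through all the points $o_l$ that is transverse to both foliations, so that it is the graph of an increasing function. Between $o_l$ and $o_{l+1}$ it lies in the rectangle
$$(x_l,x_{l+1})\times(x_{l+1},x_{l+2}).$$
On this rectangle $u$ increases one coordinate and decreases the other. Hence for $m\geq1$ the curves $\sigma$ and $u^m\sigma$ meet only at the points $o_l$. They cross transversely there, since the derivative of $u^m$ has distinct eigenvalues. The sign of the crossing depends only on the parity of $l$.

Write the action of $u$ on $\widetilde M=\Orb\times\R$ as $u(o,z)=(uo,z+\tau(o))$. Then $\tau(o_l)$ is positive for even $l$ and negative for odd $l$. Choose small coordinate rectangles $D_i$ and $D_j$ around $o_i$ and $o_j$, each with two opposite corners on $\sigma$, such that $\tau>0$ on both. Let $\sigma'$ be the part of $\sigma$ between them. Consider the loop $\bar c$ that runs along $\sigma'$, around $\partial D_j$, back along $\sigma'$ and around $\partial D_i$, with both boundaries positively oriented. It represents $\mu_i\mu_j$, so it lifts to a closed curve $c\subset A=A\times\{0\}$. The two passages along $\sigma'$ lie on different sheets, because neither meridian is conjugate into $\langle\mu_i\mu_j\rangle$. Thus $c$ is simple, and it is a core.

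The integral of $\lambda$ over $c$ is the total area of $D_i$ and $D_j$, which is as small as we like. Pushing an arc of $c$ to the appropriate side, across part of a fixed disc in $A$, we obtain an essential simple closed curve with integral zero. By Lemma \ref{connection}, the maximal contact framing of a Legendrian core is then exactly the vertical framing. It remains to show that the vertical and deck framings of $c$ differ by $\pm(j-i)$.

A curve that lies entirely above $c$ defines the vertical framing. So the difference of the two framings is, up to sign, the signed number of crossings in the projection to $A$ at which $u^mc$ passes under $c$. Every crossing lies over a point of $\bar c\cap u^m\bar c$, and these points are of two kinds.

First consider the points in $D_j$ or $u^mD_j$. Write $D_j=I\times J$ and suppose, say, that $u$ contracts $J$ and expands $I$. The band $\R\times J$ contains $u^mD_j$, and it meets $\bar c$ only in $D_j$. In the same way $I\times\R$ contains $u^{-m}D_j$ and meets $\bar c$ only in $D_j$. So any such point $o$ lies in $D_j\cap u^mD_j$. Then $u^{-1}o,\dots,u^{-m}o$ all lie in $D_j$, and the height of $u^mc$ over $o$ is
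$$\tau(u^{-1}o)+\dots+\tau(u^{-m}o)>0.$$
These crossings do not contribute, and the same holds at $D_i$.

The remaining points are the $o_l$ with $i<l<j$. Based at $o_l$, the two meridians are represented by lassos along $\sigma$. The map $u$ takes them to homotopic lassos, since $\sigma$ and $u\sigma$ are increasing graphs through the same points $o_i,\dots,o_j$. So $u$ acts trivially on the fundamental group based at $o_l$, and its lift fixes every point of $A$ over $o_l$. The curve $c$ passes through two such points, and therefore there are exactly two crossings over $o_l$. They have the same sign, because both strands are reversed when one passes from one to the other. The height of $u^mc$ at these crossings is $m\tau(o_l)$, which is negative exactly when $l$ is odd.

There are $(j-i)/2$ odd values of $l$, and they all give crossings of the same sign. This sign does not depend on $m$. The total is $\pm(j-i)$, as required.
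\end{proof}

\begin{prop}\label{distinct}
Two closed orbits of $R$ that are transversely isotopic are equal.
\end{prop}
\begin{proof}
Consider a transverse isotopy from $\gamma$ to a closed orbit $\gamma'$, and lift it to $M_u$ starting at $\gamma_0$. The lift ends at a closed orbit representing $u$, that is, at $\gamma_n$ for some even $n$. It extends to a compactly supported contact isotopy of $M_u$ (\cite{Gei}, Section 2.6). Let $\psi$ be the final map. Choose an even $N>|n|$ so large that $\gamma_{-N}$ is disjoint from the support. Then $\psi$ restricts to a contactomorphism
$$M_u\setminus(\gamma_{-N}\cup\gamma_0)\longrightarrow M_u\setminus(\gamma_{-N}\cup\gamma_n).$$

Its lift to $\widetilde M$ commutes with $u$ and takes positive meridians to positive meridians. By Nielsen's theorem it lifts further to a contactomorphism between the two covers $\widehat Y$. This lift commutes with $u$, since the lifts of $u$ are unique. It therefore preserves Legendrian cores, contact framings and deck framings, and so
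$$\tw(\gamma_{-N},\gamma_0)=\tw(\gamma_{-N},\gamma_n).$$
Proposition \ref{twisting} gives $N=N+n$. Hence $n=0$ and $\gamma'=\gamma$.
\end{proof}

\subsection{Realising the shift}
We now turn the homeomorphism $h$ into a contactomorphism.

\begin{prop}\label{realise}
There is a contactomorphism $f$ of $(M,\xi)$, homotopic to the identity, such that $f(\gamma)$ is transversely isotopic to $h(\gamma)$ for every closed orbit $\gamma$.
\end{prop}
\begin{proof}
Let $(B,\pi)$ be an open book to which $\alpha$ is adapted, and put $B'=h(B)$. We claim that $\pi\circ h^{-1}$ differs from a standard map on $M\setminus B'$ by a bounded function. Near a component of $B'$, the difference $\varphi\circ h^{-1}-\varphi$ lifts to a continuous real function on a solid torus. The difference $\theta\circ h^{-1}-\theta$ is bounded as well. Indeed, $h$ preserves the orientation and takes local stable and unstable manifolds to local stable and unstable manifolds, and $\theta$ is bounded on each of the four sectors between them. This proves the claim.

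The map $\pi$ is progressing, since it is homotopic to the map $\pi_0$ given by Theorem \ref{Birkhoff}. By compactness, $h^{-1}$ takes orbit segments of length $1$ to segments whose length is bounded below. So the standard maps homotopic to $\pi\circ h^{-1}$ are progressing too. By Lemma \ref{adapt}, the form $\alpha$ is adapted to $(B',\pi')$ for one such map $\pi'$.

Write $\pi'\circ h=\pi+w$ with $w$ a bounded real function. Let $h_1(o)$ be the point obtained by moving $h(o)$ along its orbit until $\pi'$ has changed by $-w(o)$. Then $h_1\colon M\setminus B\to M\setminus B'$ is a homeomorphism homotopic to $h$. It takes each orbit $\gamma$ to $h(\gamma)$ and satisfies $\pi'\circ h_1=\pi$. In other words, $h_1$ is a topological isomorphism of surface bundles over the circle.

On each end $h_1$ preserves the meridian and the stable framing, so it induces the identity on homology in the coordinates $(\varphi,\theta)$. Homeomorphisms of surfaces can be smoothed, and so can their isotopies. Hence $h_1$ is isotopic, through bundle isomorphisms, to a diffeomorphism that is a rotation in the tubular coordinates near each end. This diffeomorphism extends to a diffeomorphism $k$ of $M$ with
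$$k(B)=B',\qquad\pi'\circ k=\pi.$$
It induces the same outer automorphism of $G$ as $h$, so it is homotopic to the identity. If $\gamma\subset B$, then $k(\gamma)=h(\gamma)$. If $\gamma$ is any other closed orbit, then the isotopy from $k$ to $h_1$, followed by a smoothing, shows that $k(\gamma)$ and $h(\gamma)$ are isotopic through braids of $(B',\pi')$.

Now $\alpha$ and $k^*\alpha$ are both adapted to $(B,\pi)$. Let $g$ be the map given by Lemma \ref{Giroux} for this pair, and set $f=k\circ g$. Then $f$ preserves $\xi$ and is homotopic to the identity. For each closed orbit $\gamma$, the knot $k^{-1}(h(\gamma))$ is a closed Reeb orbit of $k^*\alpha$. Either it equals $\gamma$ and lies in $B$, or it is isotopic to $\gamma$ through braids. By Lemma \ref{Giroux} it is transversely isotopic to $g(\gamma)$. Applying $k$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
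\begin{proof}
Let $f$ be given by Proposition \ref{realise}. A diffeomorphism of a closed hyperbolic $3$-manifold that is homotopic to the identity is isotopic to the identity \cite{GMT}. By induction, $f^n(\gamma)$ is transversely isotopic to $h^n(\gamma)$ for every $n\in\Z$ and every closed orbit $\gamma$.

We claim that $h^n(\gamma)\neq\gamma$ for $n\neq0$. Otherwise some $a\in G$ takes $o_0$ to $o_{2n}$. Then $aua^{-1}$ generates the stabiliser of $o_{2n}$ and translates its orbit forwards, so $aua^{-1}=u$. Since $a$ commutes with the shift, we have $a^mo_0=o_{2mn}$, and no non-trivial power of $a$ lies in $\langle u\rangle$. Thus $a$ and $u$ generate a copy of $\Z^2$, which is impossible in a closed hyperbolic manifold.

The orbits $h^n(\gamma)$ are therefore pairwise distinct, and (1) follows from Proposition \ref{distinct}. If $f^n$ were contact isotopic to the identity, then $f^n(\gamma)$ would be transversely isotopic to $\gamma$. This proves (2).

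For (3), choose a Legendrian knot $\Lambda$ whose positive transverse push-off is transversely isotopic to $\gamma$. The knots $f^n(\Lambda)$, with their contact framings, are isotopic as framed knots because $f$ is smoothly isotopic to the identity. Their positive push-offs are the knots $f^n(\gamma)$ up to transverse isotopy. So by (1) no two of them are Legendrian isotopic.
\end{proof}

\begin{rem}
Hyperbolicity was not used in Propositions \ref{distinct} and \ref{realise}. They show that $f$ has infinite order on any $M$ on which some closed orbit is not conjugate into a subgroup $\Z^2$ of $G$. For the geodesic flow of a hyperbolic surface the shift is a deck transformation and $h$ fixes every orbit, in agreement with \cite{GM}.
\end{rem}

\section{Notions of triviality for contactomorphisms}\label{notions}
A contactomorphism may be trivial up to contact isotopy, or only up to smooth isotopy. Between these lies a homotopical condition. Let $\mathcal P$ be the space of cooriented plane fields on $M$.

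\begin{defn}
A contactomorphism $f$ of $(M,\xi)$ is \textbf{formally trivial} if there is a smooth isotopy $f_t$ from the identity to $f$ such that the loop $(f_t)_*\xi$ is contractible in $\mathcal P$. It is \textbf{exotic} if it is formally trivial but not contact isotopic to the identity.
\end{defn}

Thus for contactomorphisms we have the inclusions
$$\{\text{contact trivial}\}\subseteq\{\text{formally trivial}\}\subseteq\{\text{smoothly trivial}\}.$$
Theorem \ref{exotic} says that on a hyperbolic manifold the first of these groups can have infinite index in the second.

\begin{proof}[Proof of Theorem \ref{exotic}]
A trivialisation of $TM$ identifies $\mathcal P$ with the space of maps from $M$ to $S^2$. By obstruction theory, $\pi_1(\mathcal P,\xi)$ has a filtration whose successive quotients are subquotients of the groups $H^l(M;\pi_{l+1}(S^2))$, that is, of
$$H^1(M;\Z),\qquad H^2(M;\Z),\qquad H^3(M;\Z/2).$$
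For a rational homology sphere these are finite, and so $\pi_1(\mathcal P,\xi)$ is finite.

Let $f_t$ be an isotopy from the identity to $f$. Concatenating the isotopies $f_t\circ f^l$ for $0\leq l<m$ gives an isotopy from the identity to $f^m$. Its loop of plane fields is the $m$-th iterate of $(f_t)_*\xi$. So $f^m$ is formally trivial for some $m\geq1$, and it has infinite order by Theorem \ref{main}.

The exterior of the figure-eight knot is obtained by removing an orbit from the suspension of a linear Anosov map with positive eigenvalues. For $n\neq0$, surgery along this orbit \cite{Go} gives an Anosov flow with orientable foliations on the $n$-surgery. This flow is skew by a theorem of Fenley \cite{Fe}, and Marty \cite{Ma} proved that every skew Anosov flow is orbit equivalent to an Anosov Reeb flow. The manifold has first homology $\Z/n$, and for $|n|\geq5$ it is hyperbolic \cite{Th}. So Theorem \ref{main} applies.
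\end{proof}

In a rational homology sphere the Thurston-Bennequin invariant, the rotation number and the self-linking number are defined as rational numbers, and contactomorphisms preserve them. The infinite families of Legendrian and transverse knots in Theorem \ref{main} then have the same classical invariants.

Our argument gives only a lower bound for $K(M,\xi)$. An upper bound would seem to require a classification of the transverse knots in the knot type of a closed orbit.

\begin{qu}
In the situation of Theorem \ref{main}, does $f$ generate a subgroup of finite index in $\pi_0\Cont(M,\xi)$?
\end{qu}

More generally, we do not know whether the contact mapping class group of a tight contact structure on a closed hyperbolic $3$-manifold can contain $\Z^2$ or a non-abelian free group.

\end{document}
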